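\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\hG}{\widehat G}
\newcommand{\hH}{\widehat H}
\newcommand{\hX}{\widehat X}
\newcommand{\LG}{{}^LG}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\bx}{\mathbf x}
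\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Factorization of Galois periods]
{On the factorization of Galois periods over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a separable quadratic extension of global function fields,
and $H$ a semisimple group over $F$ satisfying the Hasse principle. We
consider the period over $H(F)\backslash H(\A_F)$ on a cuspidal
representation $\pi$ of $H(\A_E)$. In general, local invariant functionals
fail to be unique at infinitely many places. We prove that when the
parameter of $\pi$ is elliptic, the period is nevertheless a finite sum of
Euler products away from the ramified places. The terms are indexed by
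descents of the parameter from $E$ to $F$, and the factor at $v$ is
determined by the Frobenius class at $v$ of the descent. The group need not
be quasi-split, and $\pi$ may be non-generic and arbitrarily ramified. In
odd characteristic, it follows that the global multiplicity proposed by
Anandavardhanan and Prasad is finite for such $\pi$. For every cusp form, we
express the period by an Euler product with values in a finite dimensional
algebra.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a global field with ring of ad\`eles $\A$, and let $E$ be a
separable quadratic extension of $F$. Given a connected semisimple group $H$
over $F$, put $G=\Res_{E/F}H_E$, so that $G(\A)=H(\A_E)$. The
{\it Galois period} of a cusp form $f$ on $G(\A)$ is
$$\cP(f)=\int_{H(F)\backslash H(\A)}f(h)\,dh.$$
A cuspidal representation $\pi=\otimes\pi_v$ on which $\cP$ is not
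identically zero is called distinguished.

If each $\pi_v$ carries at most one $H(F_v)$-invariant linear form up to
scalars, then $\cP$ is a product of local forms for formal reasons. This is
what happens for ${\rm GL}_n$ \cite{Fl}, but it is not typical. At an inert
place, the number of independent invariant forms on an unramified principal
series can grow exponentially with the rank of $H$. Local theory then only
places $\cP$ in a product of infinitely many spaces of dimension greater than
one, and a general element of such a product is not a finite sum of pure
tensors.

Two cases, both over number fields, have shaped what one expects. For unitary
groups in ${\rm GL}_n(E)$, Jacquet discovered by a comparison of relative
trace formulas that the period is factorizable in spite of the local
multiplicities; see \cite{J1,J2} and the work of Feigon, Lapid and Offen
\cite{FLO}. For $H={\rm SL}_2$, Anandavardhanan and Prasad \cite{AP} showed
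that the period is factorizable for some $\pi$ and not for others. At the end
of \cite[\S 6]{AP} they proposed, as the global counterpart of the local
multiplicity, the least number $d(\pi)$ of factorizable forms with sum $\cP$.
They observed that it is $1$, $2$ or $4$ for ${\rm SL}_2$, and raised the
problem of understanding it for other groups. Distinction for ${\rm SL}_n$ has
since been studied in \cite{AM}. The conjectures of Prasad \cite{Pr}, of
Sakellaridis and Venkatesh \cite[\S 17]{SV}, and of Ben-Zvi, Sakellaridis and
Venkatesh \cite{BZSV} suggest the general answer: the period should be a sum
of Euler products indexed by the lifts of the parameter of $\pi$ to a subgroup
$\LG_X$ of $\LG$ attached to $X=G/H$. As far as we know, the cases proved so
far all rest on the theory of ${\rm GL}_n$.

In this paper we prove such a decomposition over function fields, for groups of
all types. We assume that $H$ satisfies the Hasse principle, as it does if it is
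simply connected, adjoint or split. Let $S$ be a finite set of places
containing the ramified ones. Suppose that the parameter $\varphi$ attached to
$\pi$ by V.~Lafforgue \cite{La} is {\it elliptic}, i.e., has finite centralizer
$S_\varphi$; Arthur's conjectures predict this for every tempered cuspidal
$\pi$. We show that
\begin{equation}\label{intro}
\cP=\sum_\psi\ \ell_{\psi,S}\otimes\bigotimes_{v\notin S}\ell_{\psi,v}.
\end{equation}
Here $\psi$ runs over a set of lifts of $\varphi$ to $\LG_X$, and
$\ell_{\psi,v}$ is an invariant form on $\pi_v$ determined by the conjugacy
class of $\psi(\Fr_v)$ alone. There are at most
$|H^1({\rm Gal}(E/F),S_\varphi)|$ terms. For ${\rm SL}_2$ this bound gives the
numbers found in \cite{AP}, and for $S_\varphi=1$ we get Jacquet's phenomenon
outside $S$. The same formula holds for a class of non-tempered
representations, and a weaker one for all cusp forms.

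The difficulty is at the inert places. There the spherical test functions on
$X(F_v)$ detect, roughly speaking, a square root of the Satake parameter of
$\pi_v$; for hermitian forms this is the work of Hironaka \cite{Hi}. Nothing
local relates the square roots at different places. We relate them by
extending $\cP$ to the cohomology of the stacks of $G$-shtukas, through
integration over the $H$-shtukas. The extension is invariant under the Galois
group at each leg, and so is supported on the lifts $\psi$. The main step is
then an identity saying that to insert a test function at $v$ is to
multiply by a class function of $\psi(\Fr_v)$.

Several ideas come from earlier work. Our identity is modelled on Lafforgue's
equality of Hecke and excursion operators \cite[\S 6]{La}, and we prove it with
Varshavsky's theorem on local terms \cite{Va}. Section 3 follows a
construction of Drinfeld, as developed by Lafforgue and Zhu \cite{LZ}. Feng
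\cite{Fe} used $H$-shtukas as fixed points in $G$-shtukas to construct modular
base change. Our cycles are twisted forms of the diagonal cycles studied, for
split groups, by Z.~Wang \cite{W1,W2}. The test functions we use
are closely related to the polynomials of Lusztig and Yun \cite{LY}.

Sections 2 and 3 are preparatory, and Section 4 extends the period to shtukas.
The principal results are Theorems \ref{trace}, \ref{general} and \ref{main},
and Corollary \ref{d}.

We should say what is not done here. We do not decide which lifts give a
non-zero term in \eqref{intro}, and we do not express the terms by $L$-values.
For a cuspidal representation outside the scope of Theorem \ref{main}, we do not
prove that $d(\pi)$ is finite. The method does not apply to number fields.

\section{Some lemmas about the symmetric space}

From now on $F$ is the function field of a smooth projective geometrically
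connected curve $C$ over $k=\mathbb F_q$. We assume that
$H^1(F,H)\to\prod_vH^1(F_v,H)$ has trivial kernel; this is used only in Lemma
\ref{unfold}(2). We fix a prime $\ell\nmid q$ and identify $\Ql$ with $\C$.

Let $S$ be a non-empty finite set of places such that the normalization $Y$ of
$U=C\setminus S$ in $E$ is \'etale over $U$, and $H$ has a semisimple model over
$U$. Then $\Res_{Y/U}H_Y$ is a model of $G$. We put $K_v=G(\cO_v)$ for
$v\notin S$, and $K^S=\prod_{v\notin S}K_v$. The letter $\sigma$ denotes the
Galois involution of $Y$ and of $G$. Let
$$X=\{x\in G\mid x\sigma(x)=1\},\qquad g\cdot x=gx\sigma(g)^{-1}.$$
The map $g\mapsto g^{-1}\cdot1$ identifies $H(F_v)\backslash G(F_v)$ with an
open and closed subset of $X(F_v)$. We factor the invariant measure on
$H(\A)\backslash G(\A)$ so that $K_v\cdot 1$ has volume $1$ for $v\notin S$.

A $G$-torsor $\cE$ on $U$ is the same as an $H$-torsor on $Y$. A {\it descent
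datum} on $\cE$ is an isomorphism $a:\sigma\cE\to\cE$ with $a\,\sigma(a)=1$.
Over $U$, a pair $(\cE,a)$ is the same as an $H$-torsor.

For $v\notin S$, let $I_v$ and $Y_v$ be the sets of $\bar k$-points of $U$ and
of $Y$ above $v$. For a dominant coweight $\nu$, put $\nu^*=-w_0\nu$. Let
$\Lambda_v$ be the set of Frobenius invariant families
$\lambda=(\lambda_y)_{y\in Y_v}$, where $\lambda_y$ is a dominant coweight of
the fibre of $H$ at $y$ and $\lambda_{\sigma y}=\lambda_y^*$. Let $\fX_v$ be the
stack over $k$ of $G$-torsors on the formal neighbourhood of $v$ with a descent
datum on the punctured neighbourhood. It is the quotient of the loop space of
$X$ by the positive loop group of $G$. Over $\bar k$, the loop space consists of
the families $(h_y)_{y\in Y_v}$ of loops in $H$ with $h_{\sigma y}=h_y^{-1}$, and
the action is $h_y\mapsto g_yh_yg_{\sigma y}^{-1}$. Thus the choice of one point
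of $Y_v$ above each point of $I_v$ gives
$$\fX_{v,\bar k}\cong\prod_{x\in I_v}[L^+H\backslash LH/L^+H].$$
For $\lambda\in\Lambda_v$, the corresponding product of Schubert varieties is a
closed substack $\fX_v^{\le\lambda}$ defined over $k$. Let $\Phi_\lambda$ be the
trace function of its intersection complex, scaled to be $1$ on the open
stratum. It belongs to the space $\cC_v$ of compactly supported $K_v$-invariant
functions on $X(F_v)$, and $\Phi_0$ is the characteristic function of $X(\cO_v)$.

\begin{lemma}\label{basis}
The $K_v$-orbits on $X(F_v)$ are indexed by $\Lambda_v$, and the $\Phi_\lambda$
form a basis of $\cC_v$.
\end{lemma}

\begin{proof}
By the Cartan decomposition, $\Lambda_v$ indexes the geometric orbits stable
under Frobenius. The stabilizers are products of the connected groups
$L^+H\cap t^\nu L^+Ht^{-\nu}$. By Lang's theorem, the rational points of each
such orbit form exactly one $K_v$-orbit. The $\Phi_\lambda$ are unitriangular
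with respect to the characteristic functions of these orbits.
\end{proof}

For $\Phi\in C_c^\infty(X(\A))$ and a cusp form $f$, put
$$\Theta(\Phi,f)=\int_{G(F)\backslash G(\A)}f(g)\sum_{x\in X(F)}
\Phi(g^{-1}\cdot x)\,dg.$$
This converges since $f$ has compact support, and it is a $G(\A)$-invariant
pairing. We write $R(g)$ for right translation.

\begin{lemma}\label{unfold}
Let $\Phi\in C_c^\infty(X(\A^S))$, and let $\Omega$ be a compact open
neighbourhood of $1$ in $X(F_S)$.
\begin{enumerate}
\item If $\Omega$ is small enough in terms of $f$, then
$$L(\Phi,f)=\vol(\Omega)^{-1}\Theta(1_\Omega\otimes\Phi,f)$$
does not depend on $\Omega$. The pairing $L$ is invariant under $G(\A^S)$, and
under $H(F_S)$ acting on $f$.
\item If $\Phi$ is supported on $G(\A^S)\cdot1$, then
$$L(\Phi,f)=\int_{H(\A^S)\backslash G(\A^S)}\Phi(g^{-1}\cdot1)\,\cP(R(g)f)\,dg.$$
\end{enumerate}
\end{lemma}

\begin{proof}
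Let $K'$ be a compact open subgroup of $G(F_S)$ fixing $f$, and take $\Omega$
inside the open set $K'\cdot1$. We may replace $1_\Omega/\vol(\Omega)$ by its
average over $K'$, which is $1_{K'\cdot1}/\vol(K'\cdot1)$. This proves the
independence of $\Omega$. The invariance follows, since $H(F_S)$ fixes $1$ and
preserves the measure.

In (2), only those $x\in X(F)$ contribute whose class in $H^1(F,H)$ is locally
trivial. By the Hasse principle they form the orbit $G(F)\cdot1$, and unfolding
gives the formula.
\end{proof}

\subsection{The dual group}
Let $\Gamma=\pi_1(U)$ and $\Gamma_E=\pi_1(Y)$. We have $\hG=\hH\times\hH$. An
element of $\Gamma$ acts on both factors by pinned automorphisms, and exchanges
them if it is not in $\Gamma_E$. We take $\LG=\hG\rtimes\Gamma_0$ for a
sufficiently large finite quotient $\Gamma_0$ of $\Gamma$.

Let $\vartheta$ be the involution of $\hH$ which acts on the maximal torus by
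$t\mapsto w_0(t)^{-1}$ and on the simple root vectors of the pinning by
$e_\alpha\mapsto-e_{-w_0\alpha}$. It commutes with $\Gamma$. Put
$$\hG_X=\{(h,\vartheta h)\mid h\in\hH\},\qquad \LG_X=\hG_X\rtimes\Gamma_0.$$
Up to a central twist, $\LG_X$ is the $L$-group of the opposition group of
\cite{Pr}. Let $\hX=\hG/\hG_X=\LG/\LG_X$, with base point $s_0$, and let $\cA$
be the ring of regular functions on this affine variety.

We recall the geometric Satake equivalence; see \cite{MV}, \cite[\S 5]{Zh} and
\cite[Th\'eor\`eme 12.16]{La}. For a finite set $I$ and a representation $W$ of
$(\LG)^I$, it gives a complex $\cS_W$ on the Beilinson--Drinfeld Grassmannian
$\Gr_{G,I}$ over $U^I$. This complex is equivariant for the positive loop group,
universally locally acyclic, and perverse on the fibres. We use the normalization
of weight $0$. Restriction to a diagonal corresponds to restriction of $W$. The
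cohomology of $\cS_W$ on a fibre is $W$, graded by the cocharacter $2\rho$, and
for $|I|=1$ the group $\Gamma$ acts on the part of degree $0$ through
$\Gamma_0\subset\LG$. The pinning is such that $\sum e_\alpha$ acts by cup
product with the Chern class of an ample line bundle.

Let $i:\Gr_H\to\Gr_G$ be the inclusion. On a geometric fibre over $U$ it is the
diagonal of $\Gr_H\times\Gr_H$. We write $\omega$ for dualizing complexes and
$\mathbb D$ for Verdier duality. On such a fibre, a morphism
$c:i^*\cS_W\to\omega$ defines a linear form
$$\textstyle\int c:\ W=H^*(\Gr_G,\cS_W)\to H^*(\Gr_H,\omega)\to\Ql.$$

\begin{lemma}\label{dual}
The map $c\mapsto\int c$ is an isomorphism from $\Hom(i^*\cS_W,\omega)$ onto
$(W^*)^{\hG_X}=\Hom_{\hG}(W,\cA)$.
\end{lemma}

\begin{proof}
This is a form of a well-known property of the Satake category; compare
\cite[\S VI.12]{FS}. Verdier duality on $\Gr_H$ commutes with fusion, and
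Poincar\'e duality is compatible with the K\"unneth formula. By Tannaka duality,
there is therefore an automorphism $\vartheta'$ of $\hH$ such that all the
pairings $H^*(\cS_V)\otimes H^*(\mathbb D\cS_V)\to\Ql$ are invariant under
$(h,\vartheta'h)$. They have degree $0$, so $\vartheta'$ fixes $2\rho$, and hence
preserves the torus and the Borel subgroup. Cup product with a class of degree
$2$ is self-adjoint, so $\vartheta'$ takes $\sum e_\alpha$ to its negative.
Intersection complexes are self-dual, so $\vartheta'$ takes each irreducible
representation to its dual. Hence $\vartheta'=\vartheta$.

Now let $W=V\boxtimes V'$ be irreducible. Then
$\Hom(i^*\cS_W,\omega)=\Hom(\cS_V,\mathbb D\cS_{V'})$. This space and
$(W^*)^{\hG_X}$ both have dimension $1$ if $V\cong V'$, and both vanish
otherwise. In the first case, $\int$ takes a generator to the Poincar\'e
pairing, which is non-zero and invariant under $\hG_X$.
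\end{proof}

\section{Shtukas and parameters}

We extend $G$ to a parahoric group scheme over $C$ on which $\sigma$ acts, by
choosing a $\sigma$-fixed point in the building at each place of $S$. Let $N$ be
a finite subscheme of $C$ with support $S$, and $K_N\supset K^S$ the principal
congruence subgroup of level $N$. Let $\Bun$ be the stack of $G$-torsors on $C$
trivialized along $N$. The groupoid $\Bun(k)$ contains
$G(F)\backslash G(\A)/K_N$, and we extend cusp forms to it by zero. We write
$\tau$ for the Frobenius pull-back of torsors and of their modifications.

We use the following facts from \cite[\S\S 2--4, 8, 9 and 12]{La}. The
separatedness in (a) is proved in \cite{AH}, and the first assertion of (c) is
the main theorem of Xue \cite{Xue}, whose \S 6 treats non-split groups.

\begin{enumerate}
\item[(a)] The stack $\Sht_I$ over $U^I$ classifies $\cE\in\Bun$ with a
modification $\cE\dashrightarrow\tau\cE$ at points $(x_i)_{i\in I}$, called the
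legs. Once the modification is bounded, it is a separated Deligne--Mumford stack
locally of finite type. The sheaf $\cS_W$ pulls back to a complex $\cF_W$ on it.
Let $\cH_{I,W}$ be the direct image with compact supports of $\cF_W$ on $U^I$, in
degree $0$. It is functorial in $W$, restriction to a diagonal corresponds to
restriction of $W$, and $\cH_{\emptyset,1}=C_c(\Bun(k))$.

\item[(b)] If $I=I_1\sqcup I_2$ and $W=W_1\boxtimes W_2$, the same sheaf is
obtained from the stack of chains
$\cE\dashrightarrow\cE_0\dashrightarrow\tau\cE$, with legs $I_1$ and then $I_2$,
and the tensor product of the pull-backs of $\cS_{W_1}$ and $\cS_{W_2}$. The
partial Frobenius in $I_1$ takes such a chain to
$\cE_0\dashrightarrow\tau\cE\dashrightarrow\tau\cE_0$. It is a universal
homeomorphism, and it acts on $\cH_{I,W}$ by pull-back, using the Frobenius
structure of $\cS_{W_1}$.

\item[(c)] The sheaf $\cH_{I,W}$ is an inductive limit of lisse sheaves on
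$U^I$. Its Hecke-finite part, with the partial Frobenius maps, corresponds by
Drinfeld's lemma to a union $M_{I,W}$ of continuous finite dimensional
representations of $\Gamma^I$. This is compatible with restriction to diagonals.
The space $M_{\emptyset,1}$ is the finite dimensional space of cusp forms on
$\Bun(k)$.

\item[(d)] The geometric stalks of $\cH_{I,W}$, and hence the spaces $M_{I,W}$,
are defined for all representations of $\hG^I$, and are functorial for
$\hG^I$-maps $u$. For such a map between representations of $(\LG)^I$, we have
$\gamma M(u)\gamma^{-1}=M(\gamma u\gamma^{-1})$ for $\gamma\in\Gamma^I$.
\end{enumerate}

Next we recall Drinfeld's construction \cite[\S 6]{LZ}. Let
$M=\bigoplus_VM_{\{0\},V}\otimes V^*$, where $V$ runs over the irreducible
representations of $\hG$. Then $M_{I,W}=(M\otimes W)^{\hG}$ for all $I$ and $W$.
Let $V$ be a representation of $\LG$. The action of $(1,\gamma)$ on
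$M_{\{0,1\},W\boxtimes V}$ is natural in $W$, so it comes from a
$\hG$-automorphism of $M\otimes V$. Using three legs, one sees that the
automorphisms attached to $(V,\gamma)$ and $(V',\gamma')$ commute on
$M\otimes V\otimes V'$, and that for $\gamma=\gamma'$ their product is the one
attached to $V\otimes V'$. Their matrix entries therefore generate a commutative
subalgebra $\cO$ of ${\rm End}(M)$, and define a homomorphism
$$\varphi^u:\Gamma\to\LG(\cO)$$
over $\Gamma_0$. An element $(\gamma_i)\in\Gamma^I$ acts on $(M\otimes W)^{\hG}$
through $(\varphi^u(\gamma_i))$, and $\hG$ acts on $\cO$ by conjugating
$\varphi^u$.

The elements of $\cO^{\hG}$ are the excursion operators. By
\cite[\S\S 11--12]{La}, their generalized eigenspaces on cusp forms are indexed
by $\hG$-conjugacy classes of {\it parameters}. These are the continuous
homomorphisms $\Gamma\to\LG(\Ql)$ over $\Gamma_0$ whose image has reductive
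Zariski closure. The decomposition is compatible with Hecke operators and with
change of level. If $r$ is a $\hG$-invariant function on $\LG$ and $\Fr_v$ is a
geometric Frobenius element at $v\notin S$, then $r(\varphi^u(\Fr_v))$ acts on
cusp forms as a spherical Hecke operator at $v$.

The {\it parameters of} a cusp form $f$ are those at which it has a non-zero
component. The parameters of an irreducible space $\pi$ of cusp forms are those
of its $K^S$-fixed vectors; they are finite in number. We call a parameter
$\varphi$ {\it elliptic} if its centralizer $S_\varphi$ in $\hG$ is finite. We
call it {\it regular} if, for a dense set of $\gamma\in\Gamma$, the element
$\varphi(\gamma)$ is semisimple with commutative centralizer in $\hG$. A
{\it lift} of $\varphi$ is a $\hG_X$-conjugacy class of homomorphisms
$\psi:\Gamma\to\LG_X$ which are $\hG$-conjugate to $\varphi$.

Fix a cusp form $f\in M^{\hG}$. Let $\cZ$ be the spectrum of
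$\cO/{\rm Ann}(f)\cong\cO f$. Let $\cZ_X$ be the closed subscheme on which
$\varphi^u$ takes values in $\LG_X$, and write $\psi^u$ for the restriction of
$\varphi^u$ to it. Put
$$B_f=\cO(\cZ_X)^{\hG_X}.$$

\begin{lemma}\label{finite}
The algebra $B_f$ is finite dimensional, and its local factors $B_{f,\psi}$ are
indexed by the lifts $\psi$ of the parameters of $f$.
\end{lemma}

\begin{proof}
Let $V$ be a representation of $\LG$. By (c), the translates of
$f\otimes{\rm id}_V\in M_{\{0,1\},V^*\boxtimes V}$ by the elements $(1,\gamma)$
span a finite dimensional continuous representation. So the matrix entries of
$\varphi^u(\gamma)$ on $V$ lie in a fixed finite dimensional subspace of
$\cO(\cZ)$, and are continuous in $\gamma$. Taking $V$ faithful, we see that
finitely many elements of $\Gamma$ embed $\cZ$ as a closed subscheme of some
$(\LG)^n$.

The ring $\cO(\cZ)^{\hG}$ embeds in $M^{\hG}$, so it is finite dimensional, and
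the closed orbits in $\cZ$ are the parameters of $f$. By Vinberg's theorem
\cite{Vi}, the map $(\LG_X)^n/\!/\hG_X\to(\LG)^n/\!/\hG$ is finite. Hence $B_f$
is finite over $\cO(\cZ)^{\hG}$. Its maximal ideals correspond to the closed
orbits in $\cZ_X$. By Richardson's theorem \cite{Ri}, for either group an orbit
is closed exactly when the Zariski closure of the image is reductive. So these
orbits are the lifts.
\end{proof}

\begin{lemma}\label{scalar}
Let $\psi$ be a lift of a parameter $\varphi$ of $f$. Suppose either that
$\varphi$ is elliptic, or that $\varphi$ is regular and $f$ is an eigenvector of
the Hecke operators outside $S$. Then for every $\hG_X$-invariant function $r$ on
$\LG_X$ and every $\gamma\in\Gamma$, the image of $r(\psi^u(\gamma))$ in
$B_{f,\psi}$ is the scalar $r(\psi(\gamma))$.
\end{lemma}

\begin{proof}
If $\varphi$ is elliptic, then $H^1(\Gamma,\widehat{\mathfrak g})=0$ for the
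adjoint action \cite[Lemme 4.1]{LZ}. (The adjoint local system is pure of weight
$0$ and has no invariants, and its geometric $H^1$ has weights at least $1$.) The
direct summand $\widehat{\mathfrak g}_X$ therefore has no $H^1$ either. The
tangent space of $\cZ_X$ at $\psi$ consists of continuous cocycles, so it is the
tangent space of the orbit of $\psi$. This closed orbit is thus a smooth
connected component of $\cZ_X$, and $B_{f,\psi}=\C$.

In the second case, let $r'$ be a $\hG$-invariant function on $\LG$. Then
$r'(\varphi^u(\gamma))$ is a scalar in $\cO(\cZ)$ for all Frobenius elements
$\gamma$, hence for all $\gamma$ by continuity and Chebotarev's theorem. Suppose
that $t=\psi(\gamma)$ is semisimple with commutative centralizer $Z$ in $\hG$. By
Luna's slice theorem, the completions at $t$ of $\LG/\!/\hG$ and of
$\LG_X/\!/\hG_X$ are those of $Zt$ and of $(Z\cap\hG_X)t$. So the first completed
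local ring surjects onto the second, and $r(\psi^u(\gamma))$ is a scalar in
$B_{f,\psi}$. Such $\gamma$ are dense, and continuity finishes the proof.
\end{proof}

\section{The period integral on shtukas}

Let $\Sht_I^\sigma$ be the stack of shtukas with a descent datum which respects
the level structure and the modification. Over $U$, its points are $H$-torsors
with a modification. We bound all modifications, and let $L_n$ be a jet group of
$H$ along the legs through which the action on the bounded part of $\Gr_{H,I}$
factors.

\begin{lemma}\label{model}
\begin{enumerate}
\item The map $j:\Sht^\sigma_I\to\Sht_I$ is finite.
\item The map $\Sht_I^\sigma\to[L_n\backslash\Gr_{H,I}]$ is smooth, of the same
relative dimension as $L_n$.
\item Let $\bx\in U^I(\bar k)$ be a tuple of distinct points permuted by
Frobenius. Let $D$ be a scheme \'etale over the fibre $\Sht^\sigma_{\bx}$, with a
trivialization $\nu$ of the $H$-torsor $\cE$ to order $n$ along $\bx$. Then the
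map $D\to\Gr_{H,\bx}$ defined by the trivialization $\tau\nu$ of $\tau\cE$ is
\'etale.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibre of $j$ over a shtuka $\cE$ is closed in ${\rm Isom}(\sigma\cE,\cE)$,
which is finite by (a). This gives (1).

For the rest we use the usual argument for local models
\cite[\S 2]{La}. Let $R\to R_0$ be a surjection whose kernel has square zero. The
Frobenius of $R$ factors through $R_0$. Hence, given a point over $R_0$, the
torsor $\tau\cE$ with its descent datum and level structure has a canonical lift
to $R$, which is $\tau$ of any lift of $\cE$. To lift the shtuka is therefore
just to lift a modification of this fixed torsor. After we lift a trivialization
of $\tau\cE$ along the legs, this is the same as lifting a point of $\Gr_{H,I}$.
The lifts of the trivialization form a torsor under the Lie algebra of $L_n$
tensored with the kernel, which gives (2). In (3), the trivialization $\tau\nu$
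also lifts canonically, so the map is formally \'etale.
\end{proof}

By (2), the dualizing complex of $\Gr_{H,I}$ relative to $U^I$ pulls back to that
of $\Sht_I^\sigma$.

By Lemma \ref{dual}, evaluation at $s_0$ corresponds to a morphism
$c:i^*\cS_{\cA}\to\omega$ on a geometric fibre. \'Etale locally on $U^I$, a
morphism from $i^*\cS_{V\boxtimes V'}$ to the relative dualizing complex is the
same as a morphism $\cS_V\to\mathbb D\cS_{V'}$ of Satake sheaves for $H$. Up to
shift, these sheaves are perverse, and are intermediate extensions from any dense
open subset of the base. Such morphisms are therefore equivariant, glue in the
\'etale topology, and extend uniquely from dense open subsets. As $\Gamma$ fixes
$s_0$, the morphism $c$ is defined over $U$. Its exterior power, defined where the
legs are distinct, extends to a morphism
$$c_I:i^*\cS_{\cA^{\boxtimes I}}\to\omega_{\Gr_{H,I}/U^I}.$$
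We pull back along the finite map $j$, apply $c_I$, and integrate over the fibres
of $\Sht_I^\sigma\to U^I$. This defines a map of sheaves
$$P_I:\cH_{I,\cA^{\boxtimes I}}\to\Ql,$$
and so a linear form on $(M\otimes\cA^{\otimes I})^{\hG}$, which we also call
$P_I$.

\begin{prop}\label{legs}
\begin{enumerate}
\item The form $P_I$ is the composite of $P_{\{0\}}$ with the multiplication map
$\cA^{\otimes I}\to\cA$.
\item The form $P_I$ is invariant under $\Gamma^I$.
\end{enumerate}
\end{prop}

\begin{proof}
The forms $\int c_I$ on the fibres are locally constant on $U^I$. Where the legs
are distinct they are evaluation at $(s_0,\dots,s_0)$, so the same holds on the
diagonal. By Lemma \ref{dual}, the restriction of $c_I$ to the diagonal is then
the composite of multiplication with $c$. This gives (1).

Since $P_I$ is a map of sheaves, for (2) it remains to see that it is invariant
under the partial Frobenius $\Fr_1$ in any one leg. By (c), we may check this at
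one point of $U^I(\bar k)$, and we choose a point whose coordinates lie over
distinct places. There a shtuka factors uniquely as a chain, and $\Fr_1$ commutes
with $\sigma$. So it induces a universal homeomorphism between two fibres of
$\Sht_I^\sigma$. This identifies their dualizing complexes, compatibly with
integration. We must show that it carries $c_I$ to $c_I$.

The representation $\cA$ of $\hG$ is the sum of the $V\boxtimes V$, with $V$
irreducible. On a summand of $\cA^{\boxtimes I}$, the two morphisms to be compared
have the form $\IC\otimes\IC\to\omega$, by Lemma \ref{model}(2). They are thus
determined by their restrictions to the open stratum. Let $d_i$ be the dimension
of the Schubert variety at the leg $i$, and $d=\sum d_i$. The open stratum is
smooth of dimension $d$, and on it $c_I$ identifies $j^*\cF$ with
$\omega=\bigotimes_i\Ql[2d_i](d_i)$. As $c$ is defined over $k$, the Frobenius
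structure at the first leg becomes multiplication by $q^{-d_1}$. On the other
hand, on the open stratum $\Fr_1$ is locally a base change of the Frobenius of the
open Schubert cell at the first leg. So it has degree $q^{d_1}$. The two factors
cancel.
\end{proof}

Let $f$ be a cusp form of level $N$. We define a linear form $\mu_f$ on
$\cO(\cZ\times\hX)=\cO f\otimes\cA$ by projecting onto the $\hG$-invariants and
applying $P_{\{0\}}$.

\begin{prop}\label{support}
The restriction of $\mu_f$ to $\cO(\cZ\times\hX)^{\hG}$ factors through the
surjection onto $B_f$ given by restriction to $\cZ_X\times\{s_0\}$.
\end{prop}

\begin{proof}
Let $r\in\cO(\cZ)$, $a,b\in\cA$ and $\gamma\in\Gamma$. Apply Proposition
\ref{legs}, with the element $(1,\gamma)$, to the projection of
$rf\otimes a\otimes b$ to $(M\otimes\cA\otimes\cA)^{\hG}$. Since
$\varphi^u(\gamma)$ commutes with this projection, we get
$$\mu_f\big(ra\cdot(\varphi^u(\gamma)b-b)\big)=0.$$
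So $\mu_f$ vanishes on the ideal of the subscheme of pairs $(\varphi,s)$ such that
$\varphi(\Gamma)$ fixes $s$. This subscheme is $\hG\times^{\hG_X}\cZ_X$, and its
ring of invariant functions is $B_f$.
\end{proof}

We keep the name $\mu_f$ for the resulting form on $B_f$.

\section{A trace identity}

For $v\notin S$, let $R_v$ be the algebra of regular functions on the component
$\hG_X\Fr_v$ of $\LG_X$ which are invariant under conjugation by $\hG_X$. By the
Peter--Weyl theorem, it has a basis of twisted characters, one for each
irreducible representation of $\hG_X$ isomorphic to its twist by $\Fr_v$. The
condition on the highest weight $\nu$ is $\Fr_v\nu=\nu$ if $v$ splits, and
$\Fr_v\nu=\nu^*$ if $v$ is inert. So this basis is indexed by $\Lambda_v$, like
that of $\cC_v$. In this section we show that the period integral matches the two
bases.

We need the following case of Varshavsky's theorem \cite[Theorem 2.1.3]{Va}. The
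number described in it is the local term of \cite[\S 1.2]{Va}, whose definition we
have written in Verdier dual form.

\begin{lemma}\label{local}
Let $(c_1,c_2):D\to Q\times Q$ be a morphism of separated schemes of finite type
over $\bar k$, with $c_2$ \'etale. Let $\cK$ be a constructible complex on $Q$, and
$u:c_1^*\cK\to c_2^*\cK$ a morphism. Suppose that $c_1(z)=c_2(z)=w$ and
$c_1^*\mathfrak m_w\subset\mathfrak m_z^2$, so that $z$ is an isolated fixed point.
Pull back the class of the identity in
$H^0_\Delta(Q\times Q,\cK\boxtimes\mathbb D\cK)$ to a neighbourhood of $z$, and
apply $u$ and the evaluation map. The resulting element of
$H^0_{\{z\}}(D,\omega)=\Ql$ is the trace of $u_z$ on $\cK_w$.
\end{lemma}

Put $\Omega_N=X(F_S)\cap K_N$.

\begin{theorem}\label{trace}
There are linear isomorphisms $\cC_v\to R_v$, $\Phi\mapsto\widehat\Phi$, for
$v\notin S$, with $\widehat\Phi_0=1$ and with the following property. For every
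$N$, every cusp form $f$ of level $N$, and all $\Phi_v\in\cC_v$, almost all equal
to $\Phi_0$,
$$\Theta\Big(1_{\Omega_N}\otimes\bigotimes_{v\notin S}\Phi_v,\,f\Big)
=\vol(K_N)\,\mu_f\Big(\prod_{v\notin S}\widehat\Phi_v(\psi^u(\Fr_v))\Big).$$
Each $\widehat\Phi_\lambda$ is a non-zero multiple of an irreducible twisted
character.
\end{theorem}

\begin{proof}
By Lemma \ref{basis}, it is enough to consider $\Phi_v=\Phi_{\lambda_v}$. Let
$\Sigma$ be the finite set of $v$ with $\lambda_v\ne0$. Let $I$ be the union of the
$I_v$ for $v\in\Sigma$, and $\bx\in U^I(\bar k)$ the tautological tuple. We shall
build from $f$ a cohomology class on shtukas with legs at $\bx$, and compute its
period in two ways.

For each $v$, choose once and for all a subset $J_v\subset Y_v$ mapping
bijectively onto $I_v$. Let $J$ be the union of the $J_v$ for $v\in\Sigma$, and let
$J'$ be its image under Frobenius. We say that a modification of $G$-torsors is
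{\it of type $J$} if it is bounded by $\lambda_y$ at each $y\in J$, and is trivial
at the other points of $Y$. Such modifications are parametrized by a product $Q_J$
of Schubert varieties. Its intersection complex $\IC_J$ is the Satake sheaf of a
representation $\boxtimes_{x\in I}V_{J,x}$. Here $V_{J,x}$ is irreducible on one
factor of $\hG$ and trivial on the other; in particular it remains irreducible on
$\hG_X$. We use the same notation for $J'$.

Below we identify certain simple perverse sheaves, and choose generators of
certain lines. Each of these choices is made once for each pair $(v,\lambda_v)$,
and we then take the tensor product over $\Sigma$. The coefficient sheaf on
shtukas has, at each $v$, two factors of the same parity. So no sign arises from
permuting the places. We write $a\doteq b$ if
$a=b\prod_{v\in\Sigma}\kappa(v,\lambda_v)$ for non-zero constants
$\kappa(v,\lambda_v)$ which do not depend on $\Sigma$, $N$ or $f$.

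\smallskip
{\it Step 1. The class.} Let $\cT$ and $\cT'$ be the stacks over $\bar k$ of
diagrams in $\Bun$ of the form
$$\cE\overset{\alpha}{\dashleftarrow}\cE_0\overset{\beta}{\dashrightarrow}\tau\cE
\qquad\text{and}\qquad
\cE_0\overset{\beta}{\dashrightarrow}\cE_1\overset{\alpha'}{\dashleftarrow}
\tau\cE_0$$
respectively, with $\alpha$ of type $J$, and $\beta$, $\alpha'$ of type $J'$. They
carry the sheaves
$$\cF=\alpha^*\IC_J\otimes\beta^*\IC_{J'},\qquad
\cF'=\alpha'^*\IC_{J'}\otimes\beta^*\IC_{J'}.$$
Inverting a modification replaces the Satake sheaf of an irreducible
representation by that of its dual. So, by (a) and (b), $H_c^0(\cT,\cF)$ and
$H^0_c(\cT',\cF')$ are the stalks at $\bx$ of $\cH_{I,W}$ and $\cH_{I,W'}$, where
$$W=\boxtimes_x(V_{J,x}^*\otimes V_{J',x}),\qquad
W'=\boxtimes_x(V_{J',x}^*\otimes V_{J',x}).$$
The partial Frobenius $\cT\to\cT'$ is given by $\cE_1=\tau\cE$ and
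$\alpha'=\tau\alpha$. The unit map $1\to W'$ sends $f$ to a class on $\cT'$. Let
$\zeta\in H^0_c(\cT,\cF)$ be its pull-back.

We can describe $\zeta$ explicitly. On trivializing the middle torsor $\cE_1$, the
convolution space becomes $Q_{J'}\times Q_{J'}$, and the locus where the composite
modification is trivial becomes the diagonal $\Delta$. By adjunction, the unit map
is a non-zero equivariant class in
$$H^0_\Delta(Q_{J'}\times Q_{J'},\IC_{J'}\boxtimes\IC_{J'})
=\Hom(\mathbb D\IC_{J'},\IC_{J'}).$$
This is a line. If we fix a self-duality of $\IC_{J'}$, it is spanned by the class
$[\Delta]$ of the identity. Hence
\begin{equation}\label{class}
\zeta\doteq f(\cE_0)\cdot(\tau\alpha,\beta)^*[\Delta].
\end{equation}
The class $(\tau\alpha,\beta)^*[\Delta]$ is supported on the closed substack where
$(\tau\alpha)^{-1}\beta$ is an isomorphism $\cE_0\to\tau\cE_0$. There $\cE_0$ is a
point of $\Bun(k)$, and $f(\cE_0)$ is a locally constant function with proper
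support.

\smallskip
{\it Step 2. The linear form.} Let $\cD=\cT\times_{\Sht_{\bx}}\Sht_{\bx}^\sigma$. At
a point of $\cD$, the torsor $\cE_0$ inherits a descent datum $a$ away from
$\Sigma$. The pair $z=(\cE_0,a)$ is bounded by $\lambda$: its restriction to the
formal neighbourhood of $\Sigma$ lies in
$\fX=\prod_{v\in\Sigma}\fX_v^{\le\lambda_v}$. Conversely, such a pair $z$ determines
a torsor $p_J(z)$ with a descent datum on all of $C$. It agrees with $\cE_0$ outside
$J$, and at $y\in J$ it is obtained by transporting $\cE_0$ from $\sigma y$ by means
of $a$. We define $p_{J'}(z)$ in the same way, and have
$$\tau p_J(z)=p_{J'}(\tau z).$$
Thus $\cD$ is the stack of pairs $z$ bounded by $\lambda$, with an isomorphism
$p_{J'}(z)\cong\tau p_J(z)$. The modifications $\alpha$ and $\beta$ are the natural
ones from $\cE_0$ to $p_J(z)$ and to $p_{J'}(z)$.

These two modifications identify $\fX_{\bar k}$ with the quotients of $Q_J$ and of
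$Q_{J'}$ by $\prod_{x\in I}L^+H$. So on $\fX$, both $\alpha^*\IC_J$ and
$\beta^*\IC_{J'}$ may be identified with the intersection complex $\IC$. Since
$\tau\alpha(z)=\beta(\tau z)$, the Frobenius structure
$(\tau\alpha)^*\IC_{J'}\cong\alpha^*\IC_J$ used in Step 1 becomes an isomorphism
$$u:\tau^*\IC\to\IC$$
on $\fX$. It is a product over $v$ of Weil structures on simple perverse sheaves.
Its trace function is therefore $\doteq\prod_{v\in\Sigma}\Phi_{\lambda_v}$.

Put $Q=Q_{J'}$. The position of $p_J(z)$ relative to $p_{J'}(z)$ defines a proper map
$m:Q\to\Gr_{H,\bx}$. By the description of $\cD$ just given, $m$ is the base change
along $i$ of the convolution map, so that $i^*\cS_W=m_*(\IC\otimes\IC)$. The
self-duality $\IC\otimes\IC\to\omega_Q$ gives by adjunction a non-zero morphism
$i^*\cS_W\to\omega$, which is a product over $x\in I$. By Lemma \ref{dual}, it comes
from $c_I$ through non-zero $\hG$-maps
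$$\xi_x:V_{J,x}^*\otimes V_{J',x}\to\cA.$$
Let $\xi=\boxtimes_x\xi_x$. By base change, the form $P_I\circ\xi$ on
$H^0_c(\cT,\cF)$ is obtained by restricting to $\cD$, applying
$\IC\otimes\IC\to\omega_{\cD}$, and integrating. The number we compute is
$P_I(\xi(\zeta))$.

\smallskip
{\it Step 3. The spectral computation.} Join each $x\in I$ to the base point by a
path. There are then elements $\gamma_x\in\Gamma$ such that, for every lisse sheaf
on $U$, the Frobenius map from the stalk at $\Fr(x)$ to the stalk at $x$ is
$\gamma_x$. The product of the $\gamma_x$ around the cycle $I_v$ is a geometric
Frobenius element $\Fr_v$.

By (c) and (d), the class $\zeta\in(M\otimes W)^{\hG}$ is obtained from
$f\otimes\bigotimes_x{\rm id}_{V_{J',x}}$ by applying the maps
$$\varphi^u(\gamma_x):V^*_{J',\Fr(x)}\to\cO\otimes V^*_{J,x}$$
and regrouping the factors. For $s\in\hX$, regard $\xi_x(s)$ as a map
$V_{J,x}^*\to V_{J',x}^*$. Let $r_v(\varphi,s)$ be the trace of the composite, around
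the cycle $I_v$, of the maps $\xi_x(s)\varphi(\gamma_x)$. It is a $\hG$-invariant
function on $\cZ\times\hX$, and Proposition \ref{legs}(1) gives
$$P_I(\xi(\zeta))\doteq\mu_f\Big(\prod_{v\in\Sigma}r_v\Big).$$

By Proposition \ref{support}, we may restrict $r_v$ to $\cZ_X\times\{s_0\}$. Each
$\xi_x(s_0)$ is a non-zero $\hG_X$-map between irreducible representations, so it is
an isomorphism. We can move the $\hG_X$-components of the $\psi^u(\gamma_x)$ past
these isomorphisms. Write $\psi^u(\Fr_v)=h\Fr_v$, and let $V=V^*_{J',x}$ for the
point $x$ at which the cycle starts. The composite then becomes $hT$, where $T$ is a
fixed isomorphism between $V$ and its twist by $\Fr_v$. Hence $r_v$ restricts to
$\chi_{\lambda_v}(\psi^u(\Fr_v))$, where $\chi_{\lambda_v}\in R_v$ is a twisted
character of $V$. As $\lambda$ runs over $\Lambda_v$, the $\chi_\lambda$ form a basis
of $R_v$, with $\chi_0=1$. We have shown that
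\begin{equation}\label{spectral}
P_I(\xi(\zeta))\doteq\mu_f\Big(\prod_{v\in\Sigma}
\chi_{\lambda_v}(\psi^u(\Fr_v))\Big).
\end{equation}

\smallskip
{\it Step 4. The geometric computation.} By \eqref{class}, the restriction of $\zeta$
to $\cD$ is supported where $(\tau\alpha)^{-1}\beta$ is an isomorphism. Such an
isomorphism respects the descent data. So this locus is the groupoid of pairs $z$
with an isomorphism $z\cong\tau z$, i.e., of pairs defined over $k$. Only finitely
many of them have $f(\cE_0)\neq0$, and we compute the contribution of each.

Near such a point, take a chart of $\Sht_{\bx}^\sigma$ as in Lemma \ref{model}(3),
and let $D\to\cD$ be its base change. With respect to the trivialization $\tau\nu$,
the modifications $\tau\alpha$ and $\beta$ define maps $c_1,c_2:D\to Q$. The map
$c_2$ is the base change along $m$ of the map in Lemma \ref{model}(3), so it is
\'etale. The map $c_1$ is the composite of the map $D\to Q_J$ defined by $\alpha$ and
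$\nu$ with the Frobenius $Q_J\to Q$. So it takes the maximal ideal at $c_1(z)$ into
$\mathfrak m_z^q$.

By \eqref{class} and Step 2, the contribution of $z$ in this chart is $f(\cE_0)$
times the number described in Lemma \ref{local}, for $\cK=\IC$ and the morphism $u$.
That number is the trace of $u$ at $z$. Passing from the chart to the stack divides
by the number of automorphisms. Hence
$$P_I(\xi(\zeta))\doteq\sum_{z=(\cE_0,a)}\frac{f(\cE_0)}{|{\rm Aut}(z)|}
\prod_{v\in\Sigma}\Phi_{\lambda_v}(z),$$
the sum being over the pairs defined over $k$.

If $f(\cE_0)\ne0$, then $\cE_0$ is given by some $g\in G(\A)/K_N$. A descent datum
away from $\Sigma$ is then an element $x\in X(F)$ such that $g^{-1}\cdot x$ lies in
$K_N$ at the places outside $\Sigma$. Its image in $\fX_v(k)$ is the $K_v$-orbit of
$g_v^{-1}\cdot x$. Isomorphisms of pairs $(g,x)$ are given by $G(F)$. Therefore
\begin{equation}\label{geometric}
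P_I(\xi(\zeta))\doteq\vol(K_N)^{-1}\,
\Theta\Big(1_{\Omega_N}\otimes\bigotimes_{v\notin S}\Phi_{\lambda_v},\,f\Big).
\end{equation}

Comparing \eqref{spectral} with \eqref{geometric}, we obtain the theorem with
$\widehat\Phi_\lambda=\kappa(v,\lambda)\chi_\lambda$, for suitable non-zero constants
$\kappa(v,\lambda)$ with $\kappa(v,0)=1$.
\end{proof}

\section{Factorization}

We first define the local factors. For $v\notin S$ and $g\in G(F_v)$, let $O(g)$ be
the $K_v$-orbit of $g^{-1}\cdot1$ in $X(F_v)$, and put
$$\omega_v(g,t)=\frac{\widehat{1_{O(g)}}(t)}{\vol(O(g))},\qquad t\in\hG_X\Fr_v.$$
This is a function of $g\in H(F_v)\backslash G(F_v)/K_v$ and a regular class function
of $t$, with $\omega_v(1,t)=1$. It does not depend on any automorphic form.

The following theorem makes no assumption on parameters.

\begin{theorem}\label{general}
Let $f$ be a cusp form on $G(\A)$ fixed by $K^S$, and take the level $N$ large
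enough. There is a linear form $\mu$ on the finite dimensional algebra $B_f$ such
that, for all $g\in G(\A^S)$,
$$\cP(R(g)f)=\mu\Big(\prod_{v\notin S}\omega_v(g_v,\psi^u(\Fr_v))\Big).$$
In particular, $\cP(f)=0$ unless some parameter of $f$ has a lift.
\end{theorem}

\begin{proof}
Choose $N$ so that $K_N$ fixes $f$ and Lemma \ref{unfold}(1) applies to $\Omega_N$.
Let $\mu=\vol(K_N)\vol(\Omega_N)^{-1}\mu_f$. Theorem \ref{trace} says that
\begin{equation}\label{L}
L\Big(\bigotimes_{v\notin S}\Phi_v,f\Big)
=\mu\Big(\prod_{v\notin S}\widehat\Phi_v(\psi^u(\Fr_v))\Big).
\end{equation}
Take $\Phi_v=1_{O(g_v)}/\vol(O(g_v))$. By Lemma \ref{unfold}(2), the left side is
then $\cP(R(g)f)$. If there is no lift, then $B_f=0$ by Lemma \ref{finite}.
\end{proof}

Let $\cC=\bigotimes'_{v\notin S}\cC_v$. A lift $\psi$ defines a linear form
$$e_\psi(\otimes\Phi_v)=\prod_{v\notin S}\widehat\Phi_v(\psi(\Fr_v))$$
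on $\cC$. We call two lifts {\it nearly equivalent} if they define the same form.

\begin{lemma}\label{indep}
Let $\psi_1,\dots,\psi_r$ be lifts, no two of which are nearly equivalent, and let
$S'$ be a finite set of places outside $S$. The forms $e_{\psi_j}$ remain linearly
independent on the span of the tensors with $\Phi_v=\Phi_0$ for all $v\in S'$.
\end{lemma}

\begin{proof}
On this span they are characters of the algebra
$\bigotimes_{v\notin S\cup S'}R_v$, so it is enough to see that they are distinct.
Suppose that those of $\psi_i$ and $\psi_j$ agree. Then $\psi_i(\gamma)$ and
$\psi_j(\gamma)$ have the same image in $\LG_X/\!/\hG_X$ for all Frobenius elements
$\gamma$ outside $S\cup S'$. By Chebotarev's theorem this holds for all $\gamma$, and
so $i=j$.
\end{proof}

We now come to the main theorem. Let $\pi$ be an irreducible space of cusp forms on
$G(\A)$ with a non-zero $K^S$-fixed vector. Write
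$\pi=\pi_S\otimes\bigotimes'_{v\notin S}\pi_v$, with spherical vectors
$f_v^0\in\pi_v$.

\begin{theorem}\label{main}
Suppose that every parameter of $\pi$ is elliptic or regular. Then there are lifts
$\psi_1,\dots,\psi_r$ of parameters of $\pi$, with $r\ge0$ and no two nearly
equivalent, such that on $\pi$
$$\cP=\sum_{j=1}^r\ \ell_{j,S}\otimes\bigotimes_{v\notin S}\ell_{j,v}.$$
Here $\ell_{j,S}$ is a non-zero $H(F_S)$-invariant form on $\pi_S$, and $\ell_{j,v}$
is an $H(F_v)$-invariant form on $\pi_v$, characterized by
$$\ell_{j,v}(\pi_v(g)f_v^0)=\omega_v(g,\psi_j(\Fr_v)),\qquad g\in G(F_v).$$
\end{theorem}

\begin{proof}
Let the $\psi_j$ represent the near equivalence classes of lifts of parameters of
$\pi$. They are finite in number by Lemma \ref{finite}. Let
$f^0=\otimes_{v\notin S}f_v^0$ and $f_S\in\pi_S$, and apply \eqref{L} to
$f=f_S\otimes f^0$. By Lemma \ref{scalar}, the product on the right of \eqref{L} has
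the scalar component $e_\psi(\otimes\Phi_v)$ in each factor $B_{f,\psi}$. Hence there
are numbers $\ell_{j,S}(f_S)$ with
\begin{equation}\label{sum}
L(\Phi,f_S\otimes f^0)=\sum_j\ell_{j,S}(f_S)\,e_{\psi_j}(\Phi)
\qquad(\Phi\in\cC).
\end{equation}
By Lemma \ref{indep} these numbers are uniquely determined. So each $\ell_{j,S}$ is
linear, and it is $H(F_S)$-invariant by Lemma \ref{unfold}(1). We discard the $j$ for
which it is zero.

Next we show that the local forms exist on the irreducible representations $\pi_v$.
Fix $j$ and $v\notin S$, and choose $f_S$ with $\ell_{j,S}(f_S)=1$. By Lemma
\ref{indep}, there is $\Phi^v\in\bigotimes'_{w\notin S\cup\{v\}}\cC_w$ with
$e_{\psi_i}(\Phi_0\otimes\Phi^v)=\delta_{ij}$ for all $i$. Consider the pairing
$$(\Phi_v,f_v)\mapsto L\Big(\Phi_v\otimes\Phi^v,\
f_S\otimes f_v\otimes\bigotimes_{w\notin S\cup\{v\}}f_w^0\Big)$$
between $C_c^\infty(H(F_v)\backslash G(F_v))$ and $\pi_v$. It is $G(F_v)$-invariant.
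By Frobenius reciprocity, it equals
$$\int_{H(F_v)\backslash G(F_v)}\Phi_v(g^{-1}\cdot1)\,\ell_{j,v}(\pi_v(g)f_v)\,dg$$
for an $H(F_v)$-invariant form $\ell_{j,v}$ on $\pi_v$. Take $f_v=f_v^0$ and
$\Phi_v=1_{O(g)}/\vol(O(g))$. Then \eqref{sum} gives
$\ell_{j,v}(\pi_v(g)f_v^0)=\omega_v(g,\psi_j(\Fr_v))$.

Finally, by \eqref{sum} and Lemma \ref{unfold}(2), the two sides of the asserted
identity agree on the vectors $f_S\otimes\pi(g)f^0$ with $g\in G(\A^S)$. These span
$\pi$.
\end{proof}

\begin{remark}
Every cuspidal representation of ${\rm SL}_n(\A_E)$ has elliptic parameters, by the
Langlands correspondence for ${\rm GL}_n$. Regularity allows some non-tempered
parameters. An example is the Saito--Kurokawa parameter
$\phi\oplus|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$ of ${\rm SO}_5$ over $E$, when $\phi$
has Zariski dense image in ${\rm SL}_2$. For other parameters we do not know how to
exclude a contribution from nilpotent elements of $B_f$ in Theorem \ref{general}.
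Such elements would give derivatives of Euler products.
\end{remark}

\section{The number of Euler products}

We begin by counting lifts.

\begin{lemma}\label{count}
Suppose that $\varphi$ has a lift $\psi$. Then $S_\varphi$ is isomorphic to the
centralizer $Z$ of $\psi(\Gamma_E)$ in $\hG_X$, on which ${\rm Gal}(E/F)$ acts by
conjugation through $\psi$. For this action, the lifts of $\varphi$ are in bijection
with $H^1({\rm Gal}(E/F),S_\varphi)$.
\end{lemma}

\begin{proof}
We may take $\varphi=\psi$. The lifts correspond to the $S_\varphi$-orbits on the
fixed points of $\psi(\Gamma)$ in $\hX$. Identify $\hG_X$ with $\hH$ by the first
projection, and $\hX$ with $\hH$ by $(g_1,g_2)\mapsto g_1\vartheta(g_2)^{-1}$. Then
$\gamma$ acts on $\hX$ by conjugation by $\psi(\gamma)$, followed by inversion if
$\gamma\notin\Gamma_E$. So the fixed points are the $s\in Z$ with
$\sigma(s)=s^{-1}$. The group $S_\varphi$ consists of the pairs
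$(a,\vartheta\sigma(a))$ with $a\in Z$, and such a pair acts by
$s\mapsto as\sigma(a)^{-1}$.
\end{proof}

As in \cite{AP}, a linear form on $\pi$ is {\it factorizable} if it is a product of
local forms over all places, and $d(\pi)$ is the least number of factorizable forms
with sum $\cP$. Let $m_v$ be the dimension of $\Hom_{H(F_v)}(\pi_v,\C)$. When $q$ is
odd, $m_v$ is finite by a theorem of Delorme \cite{De}.

\begin{cor}\label{d}
Suppose that $q$ is odd, and let $\pi$ and $r$ be as in Theorem \ref{main}.
\begin{enumerate}
\item The number $d(\pi)$ is finite. More precisely,
$$d(\pi)\le r\prod_{v\in S}m_v,\qquad
r\le\sum_\varphi|H^1({\rm Gal}(E/F),S_\varphi)|,$$
where $\varphi$ runs over the parameters of $\pi$ which have a lift.
\item If $H$ is simply connected, then $d(\pi)\ge r$.
\end{enumerate}
\end{cor}

\begin{proof}
Since the $m_v$ are finite, the space of $H(F_S)$-invariant forms on $\pi_S$ is the
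tensor product of the local spaces. So each $\ell_{j,S}$ is a sum of at most
$\prod_{v\in S}m_v$ pure tensors. Together with Lemma \ref{count}, this proves (1).

If $H$ is simply connected, then $H^1(F_v,H)$ is trivial, and $X(F_v)$ is a single
$G(F_v)$-orbit. Hence the functions $1_{O(g)}$ span $\cC_v$. By Lemma \ref{indep},
there is then a finite set $S'$ of places outside $S$ such that the $r$ forms
$\bigotimes_{v\in S'}\ell_{j,v}$ are linearly independent, and so are the $r$ forms
$\bigotimes_{v\notin S\cup S'}\ell_{j,v}$. Regard $\cP$ as a bilinear form between
the factors of $\pi$ in $S\cup S'$ and the remaining factors. It has rank $r$,
whereas a factorizable form has rank at most $1$.
\end{proof}

\begin{remark}
Suppose that $\pi$ is distinguished and has a single parameter $\varphi$, with
$S_\varphi=1$. Then $\varphi$ has a unique lift $\psi$, and $\cP$ is a single Euler
product outside $S$. Moreover, the period determines the Frobenius classes of $\psi$.
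Indeed, if $f\in\pi$ is fixed by $K^S$ and $\cP(f)\ne0$, then
$$\omega_v(g,\psi(\Fr_v))=\cP(R(g)f)/\cP(f)\qquad(g\in G(F_v)).$$
Here $H^1(F_v,H)$ is trivial if $H$ is simply connected, and in that case the
functions $\omega_v(g,\cdot)$ span all of $R_v$.
\end{remark}

\begin{remark}
For $H={\rm SL}_2$, the group $S_\varphi$ is trivial, $\Z/2$ or $(\Z/2)^2$, according
as $\pi$ is induced from no quadratic extension of $E$, from one, or from three. In
the first two cases $H^1({\rm Gal}(E/F),S_\varphi)$ has order $1$ and $2$. In the
third it has order $4$ if the three extensions are Galois over $F$, and order $1$ if
only one of them is. These are, case by case, the values of $d(\pi)$ given for number
fields in \cite[\S 6]{AP}.
\end{remark}

\begin{thebibliography}{BZSV}

\bibitem[AM]{AM} U. K. Anandavardhanan and N. Matringe, {\it Distinction inside
$L$-packets of ${\rm SL}(n)$}, arXiv:2010.05678.

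\bibitem[AP]{AP} U. K. Anandavardhanan and D. Prasad, {\it On the ${\rm SL}(2)$
period integral}, Amer. J. Math. 128 (2006).

\bibitem[AH]{AH} E. Arasteh Rad and U. Hartl, {\it Uniformizing the moduli stacks of
global $G$-shtukas}, Int. Math. Res. Not. (2021).

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, {\it Relative
Langlands duality}, arXiv:2409.04677.

\bibitem[De]{De} P. Delorme, {\it Constant term of smooth $H_\psi$-spherical
functions on a reductive $p$-adic group}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[FS]{FS} L. Fargues and P. Scholze, {\it Geometrization of the local
Langlands correspondence}, arXiv:2102.13459.

\bibitem[FLO]{FLO} B. Feigon, E. Lapid and O. Offen, {\it On representations
distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).

\bibitem[Fe]{Fe} T. Feng, {\it Smith theory and cyclic base change functoriality},
Forum Math. Pi 12 (2024).

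\bibitem[Fl]{Fl} Y. Flicker, {\it On distinguished representations}, J. Reine Angew.
Math. 418 (1991).

\bibitem[Hi]{Hi} Y. Hironaka, {\it Spherical functions and local densities on
hermitian forms}, J. Math. Soc. Japan 51 (1999).

\bibitem[J1]{J1} H. Jacquet, {\it Factorization of period integrals}, J. Number
Theory 87 (2001).

\bibitem[J2]{J2} H. Jacquet, {\it Kloosterman identities over a quadratic extension
II}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem[La]{La} V. Lafforgue, {\it Chtoucas pour les groupes r\'eductifs et
param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[LZ]{LZ} V. Lafforgue and X. Zhu, {\it D\'ecomposition au-dessus des
param\`etres de Langlands elliptiques}, arXiv:1811.07976.

\bibitem[LY]{LY} G. Lusztig and Z. Yun, {\it A $(-q)$-analogue of weight
multiplicities}, arXiv:1203.0521.

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, {\it Geometric Langlands duality and
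representations of algebraic groups over commutative rings}, Ann. of Math. 166
(2007).

\bibitem[Pr]{Pr} D. Prasad, {\it A `relative' local Langlands correspondence},
arXiv:1512.04347.

\bibitem[Ri]{Ri} R. W. Richardson, {\it Conjugacy classes of $n$-tuples in Lie
algebras and algebraic groups}, Duke Math. J. 57 (1988).

\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, {\it Periods and harmonic analysis
on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[Va]{Va} Y. Varshavsky, {\it Lefschetz--Verdier trace formula and a
generalization of a theorem of Fujiwara}, Geom. Funct. Anal. 17 (2007).

\bibitem[Vi]{Vi} E. B. Vinberg, {\it On invariants of a set of matrices}, J. Lie
Theory 6 (1996).

\bibitem[W1]{W1} Z. Wang, {\it Special cycle on shtukas and categorical trace},
arXiv:2509.05526.

\bibitem[W2]{W2} Z. Wang, {\it Diagonal cycles on shtukas and the adjoint
$L$-function}, arXiv:2607.25237.

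\bibitem[Xue]{Xue} C. Xue, {\it Smoothness of cohomology sheaves of stacks of
shtukas}, arXiv:2012.12833.

\bibitem[Zh]{Zh} X. Zhu, {\it An introduction to affine Grassmannians and the
geometric Satake equivalence}, IAS/Park City Math. Ser. 24 (2017).

\end{thebibliography}

\end{document}
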